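\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\I}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\title{Central configurations without symmetry in the planar $n$-body problem with equal masses for all large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every sufficiently large $n$ the planar Newtonian $n$-body problem with equal masses has at least $\exp(n^{1/3})$ central configurations which have no symmetry and are pairwise different up to similarity and permutation of the bodies. Central configurations without a line of symmetry had been established, by Moczurad and Zgliczy\'nski, for $n=8,9,10$. We also show that every finite rotation group is the full symmetry group of a central configuration of equal masses, which answers a question of Montaldi. The proofs do not use a computer.
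\end{abstract}

\textbf{keywords:} central configurations, equal masses, symmetry groups, Lyapunov--Schmidt reduction

\tableofcontents

\section{Introduction}

A configuration of $n$ point masses is called central (a CC for short) if the gravitational acceleration of each body is one and the same negative multiple of its position relative to the center of mass. Planar CCs are the shapes that can rotate rigidly under Newton's law. When the masses are equal, a planar CC is just a set of $n$ points, and its \emph{symmetry group} consists of the isometries of the plane that map this set to itself.

We study two problems for equal masses and large $n$:
\begin{itemize}[--]
\item the existence of CCs that have no line of symmetry, and
\item lower bounds for the number of different CCs.
\end{itemize}

\subsection{The state of the art}

Albouy \cite{A95,A96} proved that the CCs of four equal masses are symmetric and classified them. Moczurad and Zgliczy\'nski \cite{MZ19} used interval arithmetic to show that for $n=5,6,7$ there are exactly $5$, $9$ and $14$ planar CCs, each with a line of symmetry. For $n=8,9,10$ they proved the existence of $2$, $3$ and $11$ CCs with no such line. Examples of this kind had been found numerically by Moeckel, Sim\'o and Ferrario (see \cite{M89,F02} and the account in \cite{MZ19}). Further numerical lists are given in \cite{DZD}, and the spatial problem for $n=5,6$ is solved in \cite{MZ20}. The recent preprints on finiteness for five arbitrary masses \cite{T,CT,LL} and on symmetry in the coorbital problem \cite{HM} also concern small numbers of bodies. We know of no proof that CCs of equal masses without a line of symmetry exist for infinitely many $n$.

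For general $n$, Montaldi \cite{Mon} obtained a CC of every symmetry type by minimizing among symmetric configurations. This method guarantees that a given group is contained in the symmetry group, but it does not exclude further symmetries. He records as unknown whether a CC of equal masses can have cyclic symmetry without having dihedral symmetry \cite[Section 3.1]{Mon}.

Lower bounds for the number of CCs come from Morse theory and are surveyed in \cite{A15}. They assume non-degeneracy and count labelled configurations up to translation, scaling and rotation. Palmore's bound \cite{P73} is $(3n-4)(n-1)!/2$, and McCord's improvement \cite{McC} has order $n!\log n$. For equal masses one shape accounts for up to $2\cdot n!$ labelled configurations, so these bounds give only about $\log n$ shapes. Palmore also announced the bound $(n-2)!\,(2^{n-1}(n-2)+1)$. It is attained for widely separated masses \cite{X}, but according to \cite{A15} it has not been proved in general.

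\subsection{The main results}

As in \cite{MZ19}, two CCs are \emph{equivalent} if they differ by translation, scaling, rotation, reflection and permutation of the bodies.

\begin{theorem}\label{thm:main}
There is $n_0$ such that for every $n\geqslant n_0$ the planar Newtonian $n$-body problem with equal masses has at least $\exp(n^{1/3})$ pairwise non-equivalent CCs whose symmetry group is trivial.
\end{theorem}

\begin{theorem}\label{thm:cyclic}
The constant $n_0$ can be chosen so that the following holds for all $p\geqslant2$ and $n\geqslant n_0p^3$. If $n\equiv0$ or $1\pmod p$, then there are at least $\exp(n^{1/3}/p)$ pairwise non-equivalent planar CCs of $n$ equal masses whose symmetry group is exactly the rotation group of order $p$. For other $n$ there are none.
\end{theorem}

Theorem~\ref{thm:main} extends Theorem~2 of \cite{MZ19} from three values of $n$ to all but finitely many. Hence the property that all CCs are symmetric, proved in \cite{MZ19} for $n=5,6,7$, holds for only finitely many $n$. In the labelled count we obtain $2\cdot n!\exp(n^{1/3})$ CCs of equal masses, with no assumption of non-degeneracy. Theorem~\ref{thm:cyclic} answers Montaldi's question for every $p$.

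We have not computed $n_0$, and our estimates would give a very large value. The theorems say nothing about $n<n_0$, and they do not address finiteness.

The construction is as follows. Almost all bodies form a nearly regular polygon, which we call the \emph{ring}. Just outside the ring there is a circle on which its attraction balances the centrifugal force. Near this circle we place about $n^{1/3}$ \emph{sites}, each occupied either by one body or by a close pair of bodies aligned radially. We show that every cyclic sequence of singles and pairs is realized by a CC. Most such sequences have no symmetry, and then neither does the CC. The exponent $1/3$ appears because a pair has size about $n^{-1/3}$, and the gaps between the sites must be larger than this.

Several ingredients are borrowed. Light bodies and clusters were placed near equilibria of a restricted problem by Xia \cite{X} and Moeckel \cite{M97}; see also \cite{MZ21}. Light bodies near a circle of equilibria are the subject of the coorbital problem of Maxwell and Hall (see \cite{CLN}). The Fourier decomposition of the Hessian of the regular polygon is classical (see \cite{SW,H}). Obtaining one solution for each ordering goes back to Moulton \cite{Mou}, and a Lyapunov--Schmidt reduction followed by minimization is a standard scheme. Our problem has no small mass to send to zero. The small parameter is $1/n$, so the dimension and the number of clusters grow, and the main work is to make the estimates uniform. The proofs below do not rely on the cited results.

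Section~\ref{sec:eq} contains the equations and the notation. In Section~\ref{sec:bounds} we estimate the Hessian and the field of the ring. In Section~\ref{sec:red} we eliminate all unknowns except the angular positions of the sites. These are found in Section~\ref{sec:angles}. In Section~\ref{sec:count} we determine the symmetry groups and prove Theorems~\ref{thm:main} and~\ref{thm:cyclic}.

\section{Equations for central configurations}
\label{sec:eq}

We identify the plane with $\mathbb{C}$. The imaginary unit is $\I$ and the scalar product is $(z|z')=\re(z\overline{z'})$. The common value of the masses does not affect the shapes of CCs. We take it to be $1/N$, where $N$ is the number of bodies in the ring. For $\lambda>0$ let
\begin{equation}\label{eq:V}
V=\frac\lambda2\sum_j|q_j|^2+\frac1N\sum_{j<j'}\frac1{|q_j-q_{j'}|},
\end{equation}
where the sums run over all $n$ bodies. The critical points of $V$ are the solutions of
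\[
\lambda q_j=\frac1N\sum_{j'\neq j}\frac{q_j-q_{j'}}{|q_j-q_{j'}|^3}.
\]
Adding these equations gives $\sum_jq_j=0$. So every critical point of $V$ is a CC with center of mass at the origin.

\subsection{The data of the construction}

\begin{definition}\label{def:data}
\emph{Admissible data} consist of positive integers $n,p,k$, a number $\chi\in\{0,1\}$ and a sequence $\mu:\mathbb{Z}\to\{1,2\}$ such that
\begin{itemize}
\item $3\leqslant k\leqslant2n^{1/3}$, $p$ divides $k$, and $\mu_{i+k/p}=\mu_i$ for all $i$;
\item $n\equiv\chi\pmod p$, and $\chi=0$ if $p=1$.
\end{itemize}
\end{definition}

There will be $k$ sites, with $\mu_i$ bodies in the $i$-th site, and $\chi$ bodies at the origin. For Theorem~\ref{thm:main} only the case $p=1$, $\chi=0$ is needed. We put
\[
K=\mu_1+\dots+\mu_k\leqslant4n^{1/3},\qquad N=n-K-\chi .
\]
Then $p$ divides $N$, and $N/n\to1$ as $n\to\infty$.

Throughout, $n$ is larger than a suitable absolute constant. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leqslant CB$ with an absolute constant $C$. For positive quantities, $A\asymp B$ means $A\lesssim B\lesssim A$. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in the data and in all variables. Let
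\begin{equation}\label{eq:scales}
L=\log n,\qquad \delta=n^{-3/5},\qquad \sigma=n^{-1/3}L^{-3/5}.
\end{equation}
The number $\delta$ will bound the deformation of the ring, and $\sigma$ will be a lower bound for the gaps between the sites. Note that $k\sigma=o(1)$.

Finally, let $t_j=2\pi j/N$, $\omega=e^{2\pi\I/N}$ and
\begin{equation}\label{eq:lambda}
\lambda=\frac1{4N}\sum_{\nu=1}^{N-1}\frac1{\sin(\pi\nu/N)}=\frac L{2\pi}+O(1).
\end{equation}
With this $\lambda$ the $N$ points $\omega^j$, in the absence of other bodies, form a critical point of (\ref{eq:V}).

\section{A priori bounds for the ring}
\label{sec:bounds}

From now on $q_j$ denotes a body of the ring. We write
\[
q_j=\omega^j(1+u_j),\quad j\in\mathbb{Z}/N\mathbb{Z},\qquad
\|u\|^2=\frac1N\sum_j\left(|u_j|^2+N^2|u_{j+1}-u_j|^2\right).
\]
The definition and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:sobolev}
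\max_j|u_j|\lesssim\|u\|,\qquad\max_j|u_{j+1}-u_j|\leqslant N^{-1/2}\|u\|.
\end{equation}
To remove rotations we take $u$ in the real vector space
\[
X=\Big\{u\in\mathbb{C}^N:\ \sum_j\im u_j=0\Big\}.
\]
All derivatives with respect to $u$ are taken in $X$ and measured in the norm $\|\cdot\|$.

\subsection{The Hessian of the regular polygon}

Let
\[
R(u)=\frac\lambda{2N}\sum_j|q_j|^2+\frac1{N^2}\sum_{j<j'}\frac1{|q_j-q_{j'}|}.
\]
By (\ref{eq:lambda}), $DR(0)=0$. We regard $H=D^2R(0)$ as an operator from $X$ to its dual $X^*$. Define the Fourier coefficients of $u$ by
\[
\re u_j=\sum_lA_l\omega^{lj},\qquad\im u_j=-\I\sum_lB_l\omega^{lj},\qquad-N/2<l\leqslant N/2 .
\]
Then $X$ is given by $B_0=0$, and
\begin{equation}\label{eq:parseval}
\|u\|^2\asymp\sum_l(1+l^2)\left(|A_l|^2+|B_l|^2\right).
\end{equation}

\begin{lemma}\label{lem:hess}
With respect to the pairing $\frac1N\sum_j(u_j|v_j)$, the operator $H$ multiplies $A_0$ by $3\lambda$ and acts on $(A_l,B_l)$, $l\ne0$, by a real symmetric matrix $H_l$. These matrices are invertible, and
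\[
\|H_l^{-1}\|\lesssim\frac1{l^2}\quad\text{for all }l\neq0,\qquad
\|H_l^{-1}\|\lesssim\frac1{l^2L}\quad\text{for }1\leqslant|l|\leqslant L^2 .
\]
In particular $\|H^{-1}\|_{X^*\to X}\lesssim1$.
\end{lemma}
\textbf{Proof:}
For $1\leqslant\nu\leqslant N-1$ put $\varphi=\pi\nu/N$, $s=\sin\varphi$, $c=\cos\varphi$, $s_l=\sin l\varphi$ and $c_l=\cos l\varphi$. The second derivative of $1/|x|$ in a direction with components $x_\parallel$ along $x$ and $x_\perp$ across $x$ is $(2x_\parallel^2-x_\perp^2)/|x|^3$.

Consider the bodies $j$ and $j+\nu$, and let $\psi=t_j+\varphi$. Their chord is $2\I se^{\I\psi}$ and its variation is $e^{\I\psi}(e^{\I\varphi}u_{j+\nu}-e^{-\I\varphi}u_j)$. Hence
\begin{align*}
x_\parallel&=\im(e^{\I\varphi}u_{j+\nu}-e^{-\I\varphi}u_j)=2\sum_l(sc_lA_l+cs_lB_l)e^{\I l\psi},\\
x_\perp&=\re(e^{\I\varphi}u_{j+\nu}-e^{-\I\varphi}u_j)=2\I\sum_l(cs_lA_l+sc_lB_l)e^{\I l\psi}.
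\end{align*}
Parseval's identity in $j$ shows that $H[u,u]$ equals
\[
\sum_l\Big(\lambda|A_l|^2+\lambda|B_l|^2+\frac1{4N}\sum_{\nu=1}^{N-1}\frac{2|sc_lA_l+cs_lB_l|^2-|cs_lA_l+sc_lB_l|^2}{s^3}\Big).
\]
Therefore
\[
H_l=\begin{pmatrix}\lambda+2\alpha_l-\beta_l&\gamma_l\\ \gamma_l&\lambda+2\beta_l-\alpha_l\end{pmatrix},
\]
where
\[
\alpha_l=\frac1{4N}\sum_\nu\frac{c_l^2}s,\qquad
\beta_l=\frac1{4N}\sum_\nu\frac{c^2s_l^2}{s^3},\qquad
\gamma_l=\frac1{4N}\sum_\nu\frac{c\,c_ls_l}{s^2}.
\]
Note that $0\leqslant\alpha_l\leqslant\lambda$. For $l=0$ we get $H_0=\operatorname{diag}(3\lambda,0)$. For $l=\pm1$ we have $\alpha_l=\beta_l=|\gamma_l|$, so the eigenvalues of $H_l$ are $\lambda$ and $\lambda+2\alpha_l$.

Let $2\leqslant|l|\leqslant N/2$. If $\nu\leqslant N/(2|l|)$, then $c^2\geqslant1/2$, $|s_l|\geqslant2|l|\varphi/\pi$ and $s\leqslant\varphi$. We keep in $\beta_l$ only these terms and the equal terms with index $N-\nu$. This gives
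\begin{equation}\label{eq:beta}
\beta_l\geqslant\frac{l^2}{\pi^3}\sum_{\nu\leqslant N/(2|l|)}\frac1\nu\geqslant\frac{l^2}{\pi^3}\max\Big(1,\log\frac N{2|l|}\Big).
\end{equation}
We claim that $\beta_l\geqslant\frac72\lambda$. For $|l|>L^2$ this is immediate from (\ref{eq:beta}). For $5\leqslant|l|\leqslant L^2$ it follows from (\ref{eq:beta}) and (\ref{eq:lambda}), because $25/\pi^3>7/(4\pi)$. For $|l|=2,3,4$ the function $c^2s_l^2/s^3-l^2/s$ is bounded on $0<\varphi<\pi$, so $\beta_l=l^2\lambda+O(1)$. This proves the claim.

Consequently the first diagonal entry of $H_l$ is at most $3\lambda-\beta_l\leqslant-\beta_l/7$, and the second is at least $2\beta_l$. With $J=\operatorname{diag}(-1,1)$ we obtain $\re\langle H_lv,Jv\rangle\geqslant\beta_l|v|^2/7$ for all $v\in\mathbb{C}^2$, since the terms with $\gamma_l$ cancel. Thus $\|H_l^{-1}\|\leqslant7/\beta_l$, and (\ref{eq:beta}) gives both bounds. The last assertion follows from (\ref{eq:parseval}).
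\qed

\begin{lemma}\label{lem:nonlin}
If $\|u\|\leqslant\delta$, then the points $q_j$ are distinct and
\[
\|D^2R(u)-H\|\lesssim Ln^{-1/10}.
\]
\end{lemma}
\textbf{Proof:}
For $v\in X$ and $1\leqslant\nu\leqslant N/2$ let $\Delta_{j\nu}v=\omega^{j+\nu}v_{j+\nu}-\omega^jv_j$. We have $|\Delta_{j1}v|\leqslant|v_{j+1}-v_j|+2\pi|v_j|/N$. Telescoping gives
\[
|\Delta_{j\nu}v|\lesssim\nu N^{-1/2}\|v\|,\qquad
\frac1N\sum_j|\Delta_{j\nu}v|^2\lesssim\frac{\nu^2}{N^2}\|v\|^2 .
\]
Since $N^{1/2}\delta=o(1)$, the first bound shows that $|q_{j+\nu}-q_j|\asymp\nu/N$ whenever $\|u\|\leqslant\delta$. For unit vectors $v,v',v''$ we apply the first bound to $v$ and the second to $v'$ and $v''$:
\[
|D^3R(u)[v,v',v'']|\lesssim\frac1{N^2}\sum_{\nu,j}\frac{N^4}{\nu^4}|\Delta_{j\nu}v||\Delta_{j\nu}v'||\Delta_{j\nu}v''|
\lesssim N^{1/2}\sum_\nu\frac1\nu\lesssim Ln^{1/2}.
\]
Now integrate along the segment from $0$ to $u$.
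\qed

\subsection{The field outside the ring}

The terms of $V$ that describe one additional body at $z$ in the field of the ring are
\[
W(z,u)=\frac\lambda2|z|^2+\frac1N\sum_j\frac1{|z-q_j|}.
\]
We compare $W$ with its analogue for a uniform circle,
\[
W_0(z)=w(|z|)=\frac\lambda2|z|^2+\frac1{2\pi}\int_0^{2\pi}\frac{dt}{|z-e^{\I t}|},\qquad|z|>1 .
\]

\begin{lemma}\label{lem:valley}
The function $w$ has a unique critical point $\rho$ in $(1,\infty)$. It satisfies
\[
d:=\rho-1\asymp1/L,\qquad\kappa:=w''(\rho)\asymp L^2 .
\]
\end{lemma}
\textbf{Proof:}
Write $(1-x)^{-1/2}=\sum_{j\geqslant0}b_jx^j$, so that $b_j=4^{-j}\binom{2j}j$ and $b_j^2\asymp1/(j+1)$. By Parseval's identity,
\[
w(r)=\frac{\lambda r^2}2+\sum_{j\geqslant0}b_j^2r^{-2j-1}.
\]
Differentiating term by term, we find for $r>1$
\[
\lambda r-w'(r)\asymp\frac1{r^2-1},\qquad w''(r)-\lambda\asymp\frac r{(r^2-1)^2}.
\]
So $w'$ increases from $-\infty$ to $+\infty$, and its zero satisfies $\rho(\rho^2-1)\asymp1/\lambda$. Both estimates follow.
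\qed

Let $\mathcal{A}$ be the annulus $\big||z|-\rho\big|\leqslant d/2$. For $z\in\mathcal{A}$ and $|t-\arg z|\leqslant\pi$ we have $|z-e^{\I t}|\asymp d+|t-\arg z|$. Hence
\begin{equation}\label{eq:kernel}
\int_0^{2\pi}\frac{dt}{|z-e^{\I t}|^r}\lesssim L^{r-1},\qquad r=2,3,4 .
\end{equation}
Moreover $\delta=o(d)$, so
\begin{equation}\label{eq:compare}
|z-q|\asymp|z-e^{\I t}|\qquad\text{if }z\in\mathcal{A}\text{ and }q=e^{\I t}+O(\delta).
\end{equation}

\begin{lemma}\label{lem:field}
For $z\in\mathcal{A}$ and $\|u\|\leqslant\delta$ we have
\begin{gather*}
|D^3W_0(z)|\lesssim L^3,\qquad|D_z^r(W(z,u)-W_0(z))|\lesssim L^{r+1}\delta\quad(r=1,2),\\
\|D_uW\|\lesssim L,\qquad\|D_u^2W\|+\|D_uD_zW\|\lesssim L^2 .
\end{gather*}
\end{lemma}
\textbf{Proof:}
The $r$-th derivative of $1/|x|$ is $O(|x|^{-r-1})$, so (\ref{eq:kernel}) gives the first bound. If $|t-t_j|\leqslant\pi/N$, then $q_j=e^{\I t}+O(\delta)$. By the mean value theorem and (\ref{eq:compare}),
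\[
D_z^r|z-q_j|^{-1}-D_z^r|z-e^{\I t}|^{-1}=O\big(\delta|z-e^{\I t}|^{-r-2}\big).
\]
Integration over $t$ gives the second bound. In the same way
\[
\frac1N\sum_j|z-q_j|^{-r}\lesssim L^{r-1},\qquad r=2,3 .
\]
Together with (\ref{eq:sobolev}) this gives the remaining bounds.
\qed

\section{The reduced system of equations}
\label{sec:red}

The goal of this section is to solve, for given angular positions of the sites, all equations other than the angular ones.

\subsection{Coordinates for the sites}

Let $h=(4N\kappa)^{-1/3}\asymp n^{-1/3}L^{-2/3}$. By (\ref{eq:scales}),
\begin{equation}\label{eq:order}
\delta=o(h),\qquad h=o(\sigma),\qquad\sigma=o(d).
\end{equation}
The angular positions are described by a real sequence $\theta=(\theta_i)_{i\in\mathbb{Z}}$ with $\theta_{i+k}=\theta_i+2\pi$. Its \emph{gaps} are $g_i=\theta_{i+1}-\theta_i$. Let $\Omega$ be the set of those $\theta$ for which all gaps exceed $\sigma/2$.

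The sites are numbered modulo $k$. The $i$-th site consists of $\mu_i$ bodies, which we call \emph{satellites}, at the points
\begin{equation}\label{eq:sat}
z_a=e^{\I\theta_i}(\rho+y_a),\qquad
y_a=\begin{cases}x_i&\text{if }\mu_i=1,\\ x_i\pm(h+\zeta_i)&\text{if }\mu_i=2.\end{cases}
\end{equation}
Here $x_i\in\mathbb{R}$ and $\zeta_i\in\mathbb{C}$. We put $\xi_i=x_i$ in the first case and $\xi_i=(x_i,\zeta_i)$ in the second, and we use the norm $|\xi|=\max_i|\xi_i|$. We always assume $|\xi|\leqslant h/4$, so that $|y_a|\leqslant2h$ and $z_a\in\mathcal{A}$.

The numbers $\rho+x_i$ and $\theta_i$ are the polar coordinates of the center of the $i$-th site. Hence $(\theta,\xi)$ are local coordinates for the positions of all $K$ satellites. If $\chi=1$, the one remaining body is held at the origin.

We now regard $V$ as a function of $(\theta,u,\xi)$. Define
\[
S_i(\xi_i)=\begin{cases}\frac12\kappa x_i^2&\text{if }\mu_i=1,\\[1mm]
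\kappa x_i^2+\kappa(h+\re\zeta_i)^2+2\kappa h^3/|h+\zeta_i|&\text{if }\mu_i=2.\end{cases}
\]
Since $2\kappa h^3=1/(2N)$, this is the sum of $\frac\kappa2(\re y_a)^2$ over the site, plus the interaction within the site. We have $\nabla S_i(0)=0$. The matrix $M_i=D^2S_i(0)$ equals $\kappa$ if $\mu_i=1$. If $\mu_i=2$, it equals $\operatorname{diag}(2\kappa,6\kappa,-2\kappa)$ in the coordinates $(x_i,\re\zeta_i,\im\zeta_i)$. Thus
\begin{equation}\label{eq:S}
\|M_i^{-1}\|\leqslant1/\kappa,\qquad\|D^2S_i(\xi_i)-M_i\|\lesssim\kappa|\xi_i|/h .
\end{equation}
With this notation
\[
V=NR(u)+\sum_{i=1}^kS_i(\xi_i)+Kw(\rho)+E,
\]
where
\begin{gather*}
E=\sum_a\Big(W(z_a,u)-w(\rho)-\frac\kappa2(\re y_a)^2\Big)+V_1+V_2,\\
V_1=\frac1N{\sum_{a<b}}'\frac1{|z_a-z_b|},\qquad
V_2=\frac\chi N\Big(\sum_j\frac1{|q_j|}+\sum_a\frac1{|z_a|}\Big).
\end{gather*}
The prime means that $a$ and $b$ belong to different sites.

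\begin{lemma}\label{lem:E}
For $\theta\in\Omega$, $\|u\|\leqslant\delta$, $|\xi|\leqslant h/4$ and every $i$ we have
\begin{gather}
N^{-1}\|D_uE\|\lesssim Ln^{-2/3},\qquad N^{-1}\big(\|D_u^2E\|+\|D_\xi D_uE\|\big)\lesssim L^2n^{-2/3},\label{eq:E1}\\
|\nabla_{\xi_i}E|=o(\kappa h),\qquad\|D_\xi\nabla_{\xi_i}E\|=o(\kappa),\qquad\|D_u\nabla_{\xi_i}E\|\lesssim L^2.\label{eq:E2}
\end{gather}
\end{lemma}
\textbf{Proof:}
The first two derivatives of $V_2$ are $O(1)$ with respect to $u$ and $O(1/N)$ with respect to $\xi_i$, and its mixed derivatives vanish. So $V_2$ satisfies all the stated bounds. The term $V_1$ does not depend on $u$. Hence (\ref{eq:E1}) and the last bound in (\ref{eq:E2}) follow from Lemma~\ref{lem:field} and $K/N\lesssim n^{-2/3}$.

The second order Taylor polynomial of $y\mapsto w(|\rho+y|)$ at $0$ is $w(\rho)+\frac\kappa2(\re y)^2$. By Lemma~\ref{lem:field}, the $a$-th summand in $E$, as a function of $y_a$, has gradient $O(L^2\delta+L^3h^2)=o(\kappa h)$ and Hessian $O(L^3\delta+L^3h)=o(\kappa)$.

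It remains to treat $V_1$. Since $h=o(\sigma)$, the distance between satellites of different sites is comparable to the angular distance between these sites. Fix a site and go around the circle from it in either direction. The $\nu$-th site that we meet is reached after an angle of at least $\nu\sigma/2$. The series $\sum\nu^{-2}$ and $\sum\nu^{-3}$ converge and $1/N=4\kappa h^3$, so
\[
|\nabla_{\xi_i}V_1|\lesssim\frac1{N\sigma^2}=4\kappa h\Big(\frac h\sigma\Big)^2,\qquad
\|D_\xi\nabla_{\xi_i}V_1\|\lesssim\frac1{N\sigma^3}=4\kappa\Big(\frac h\sigma\Big)^3 .
\]
By (\ref{eq:order}) these are $o(\kappa h)$ and $o(\kappa)$.
\qed

\subsection{Elimination of the ring and of the internal variables}

\begin{theorem}\label{thm:red}
There is an absolute constant $\varepsilon\in(0,1/4]$ such that for every $\theta\in\Omega$ the system
\begin{equation}\label{eq:fast}
D_uV=0,\qquad\nabla_\xi V=0
\end{equation}
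has exactly one solution $(u(\theta),\xi(\theta))$ with $u\in X$, $\|u\|\leqslant\delta$ and $|\xi|\leqslant\varepsilon h$. This solution depends smoothly on $\theta$.
\end{theorem}
\textbf{Proof:}
The solutions of (\ref{eq:fast}) are the fixed points of
\[
T(u,\xi)=\Big(u-H^{-1}\big(DR(u)+N^{-1}D_uE\big),\ \big(\xi_i-M_i^{-1}(\nabla S_i+\nabla_{\xi_i}E)\big)_i\Big).
\]
We use the norm $\max\big(\|u\|/\delta,\,|\xi|/(\varepsilon h)\big)$, with $\varepsilon$ independent of $n$. By Lemmas~\ref{lem:hess} and~\ref{lem:E} and by (\ref{eq:S}), the components of $T(0,0)$ are $O(Ln^{-2/3})=o(\delta)$ and $o(h)$. So $T(0,0)$ has norm $o(1)$.

On the closed unit ball, the same estimates and Lemma~\ref{lem:nonlin} bound the four blocks of $DT$ in this norm as follows:
\[
\begin{array}{ll}
\text{from $u$ to $u$:}&O(Ln^{-1/10}+L^2n^{-2/3})=o(1),\\[1mm]
\text{from $\xi$ to $u$:}&O(L^2n^{-2/3}\,\varepsilon h/\delta)=o(1),\\[1mm]
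\text{from $u$ to $\xi$:}&O\big(L^2\kappa^{-1}\,\delta/(\varepsilon h)\big)=o(1),\\[1mm]
\text{from $\xi$ to $\xi$:}&O(\varepsilon)+o(1).
\end{array}
\]
Fix $\varepsilon$ so that the term $O(\varepsilon)$ is at most $1/4$. Then $\|DT\|\leqslant1/2$ for large $n$. Hence $T$ is a contraction of the closed unit ball into its interior. The fixed point is smooth in $\theta$ by the implicit function theorem.
\qed

We define the \emph{reduced potential} on $\Omega$ by
\[
\Phi(\theta)=V(\theta,u(\theta),\xi(\theta)).
\]
By (\ref{eq:fast}), $\partial\Phi/\partial\theta_i$ is the partial derivative of $V$ with $u$ and $\xi$ fixed. A change of $\theta_i$ rotates the $i$-th site rigidly about the origin. This affects neither $V_2$ nor the interaction within the site. Therefore
\begin{equation}\label{eq:dPhi}
\frac{\partial\Phi}{\partial\theta_i}=\sum_{a\text{ in site }i}\big(\nabla_zW(z_a,u(\theta))\,\big|\,\I z_a\big)+\frac{\partial V_1}{\partial\theta_i}.
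\end{equation}

\subsection{The torque exerted by the ring}

The satellites deform the ring, and the deformed ring acts back on them. The next lemma bounds this effect.

\begin{lemma}\label{lem:torque}
Let $\theta\in\Omega$, $u=u(\theta)$ and $z\in\mathcal{A}$. Then
\[
\big|\big(\nabla_zW(z,u)\,\big|\,\I z\big)\big|\lesssim n^{-2/3}L\log L .
\]
\end{lemma}
\textbf{Proof:}
For $v\in X$ let $v(t)$ be the $2\pi$-periodic piecewise linear function with $v(t_j)=v_j$. Its derivative satisfies $\int_0^{2\pi}|\dot v|^2dt\lesssim\|v\|^2$.

\emph{Step 1: the linear part of $u$.} Put
\[
v=-H^{-1}\Big(N^{-1}\sum_aD_uW(z_a,0)\Big),\qquad\tilde v=u-v .
\]
The first equation in (\ref{eq:fast}) reads
\[
DR(u)+N^{-1}\sum_aD_uW(z_a,u)+N^{-1}D_uV_2=0 .
\]
Lemmas~\ref{lem:hess}, \ref{lem:nonlin} and~\ref{lem:field} give
\begin{equation}\label{eq:rem}
\|\tilde v\|\lesssim Ln^{-1/10}\delta+L^2n^{-2/3}\delta+n^{-1}\lesssim Ln^{-7/10}.
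\end{equation}

\emph{Step 2: a pointwise bound for $\dot v$.} For $v'\in X$ we have
\[
D_uW(z_a,0)[v']=\frac1N\sum_j\big(f_a(t_j)\,\big|\,v'_j\big),\qquad
f_a(t)=e^{-\I t}\frac{z_a-e^{\I t}}{|z_a-e^{\I t}|^3}.
\]
By (\ref{eq:kernel}) and (\ref{eq:compare}),
\[
\frac1N\sum_j|f_a(t_j)|\lesssim L,\qquad\sum_j|f_a(t_{j+1})-f_a(t_j)|\leqslant\int_0^{2\pi}|\dot f_a|\,dt\lesssim L^2 .
\]
Since $|\omega^l-1|\geqslant4|l|/N$, summation by parts shows that for $l\neq0$ the $l$-th Fourier coefficients of the sequence $f_a(t_j)$ are $O(\min(L,L^2/|l|))$. Let $A_l,B_l$ be the Fourier coefficients of $v$. By Lemma~\ref{lem:hess},
\begin{equation}\label{eq:lip}
\begin{split}
\sup_t|\dot v(t)|&\lesssim\sum_{l\neq0}|l|\big(|A_l|+|B_l|\big)\\
&\lesssim\frac KN\Big(\sum_{1\leqslant|l|\leqslant L^2}\frac1{|l|}+\sum_{|l|>L^2}\frac{L^2}{l^2}\Big)\lesssim n^{-2/3}\log L .
\end{split}
\end{equation}

\emph{Step 3: integration along the ring.} Let $\Gamma(q)=1/|z-q|$ and $G(q)=-(\nabla\Gamma(q)|\I q)$. The distance $|z-q|$ is invariant under simultaneous rotation of $z$ and $q$, so
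\[
\big(\nabla_zW(z,u)\,\big|\,\I z\big)=\frac1N\sum_jG(q_j).
\]
Consider the closed curve $Q(t)=e^{\I t}(1+u(t))$. By (\ref{eq:sobolev}), $|Q(t)-q_j|\lesssim1/N$ for $|t-t_j|\leqslant\pi/N$. Also $|\nabla G(q)|\lesssim|z-q|^{-3}$ near the unit circle. Hence (\ref{eq:kernel}) and (\ref{eq:compare}) give
\[
\frac1N\sum_jG(q_j)=\frac1{2\pi}\int_0^{2\pi}G(Q(t))\,dt+O(L^2/N).
\]
The derivative of $\Gamma(Q(t))$ has integral zero, and $\dot Q=\I Q+e^{\I t}\dot u$. Therefore
\[
\int_0^{2\pi}G(Q)\,dt=\int_0^{2\pi}\big(\nabla\Gamma(Q)\,\big|\,e^{\I t}\dot u\big)\,dt
\lesssim\int_0^{2\pi}\frac{|\dot u(t)|}{|z-e^{\I t}|^2}\,dt .
\]
We split $u=v+\tilde v$. By (\ref{eq:kernel}) and the Cauchy--Schwarz inequality, the last integral is $O(L\sup|\dot v|+L^{3/2}\|\tilde v\|)$. The lemma now follows from (\ref{eq:rem}) and (\ref{eq:lip}), since $7/10>2/3$.
\qed

\section{Solution of the angular equations}
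\label{sec:angles}

We look for a minimum of $\Phi$ on the convex set
\[
\mathcal{D}=\{\theta:\ g_i\geqslant\sigma\ \text{ and }\ \theta_{i+k/p}=\theta_i+2\pi/p\ \text{ for all }i\}\subset\Omega .
\]
This set is not empty, because $k\sigma=o(1)$. The function $\Phi$ does not change when $2\pi$ is added to all $\theta_i$, and $\mathcal{D}$ is compact modulo this shift. So the minimum is attained.

\subsection{Exclusion of the boundary}

\begin{lemma}\label{lem:interior}
If $\theta$ minimizes $\Phi$ on $\mathcal{D}$, then $g_i>\sigma$ for all $i$.
\end{lemma}
\textbf{Proof:}
Suppose that $g_{i_0}=\sigma$. Then $g_i=\sigma$ for all $i\equiv i_0\pmod{k/p}$. Define $\theta^*$ by $\theta_1^*=\theta_1$ and
\[
g_i^*=\begin{cases}\pi/k+\pi/p&\text{if }i\equiv i_0\pmod{k/p},\\ \pi/k&\text{otherwise.}\end{cases}
\]
Any $k/p$ consecutive gaps $g_i^*$ add up to $2\pi/p$, and $\pi/k>\sigma$. So $\theta^*\in\mathcal{D}$. Let $Y=\theta^*-\theta$; then $|Y_i|\leqslant2\pi$. By convexity of $\mathcal{D}$ and minimality,
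\begin{equation}\label{eq:min}
D\Phi(\theta)[Y]\geqslant0 .
\end{equation}
On the other hand, (\ref{eq:dPhi}), Lemma~\ref{lem:torque} and $K\lesssim n^{1/3}$ give
\begin{equation}\label{eq:split}
N\,D\Phi(\theta)[Y]=N\,D_\theta V_1[Y]+O(n^{2/3}L\log L).
\end{equation}

Take two different sites. Label them $i$ and $i+\nu$, with $1\leqslant\nu\leqslant k-1$, in such a way that $\tau=\theta_{i+\nu}-\theta_i\leqslant\pi$. For each $\nu$ there are at most $k$ such pairs of sites. Put $\tau^*=\theta^*_{i+\nu}-\theta^*_i$, so that $\tau^*\geqslant\pi\nu/k$. A satellite $a$ of the first site and a satellite $b$ of the second contribute to $N\,D_\theta V_1[Y]$ the term
\[
F_{ab}\,(\tau-\tau^*),\qquad F_{ab}=\frac{|z_a||z_b|\sin(\arg z_b-\arg z_a)}{|z_a-z_b|^3}.
\]
Here $\arg z_b-\arg z_a=\tau+O(h)$, $\tau\geqslant\sigma$ and $h=o(\sigma)$. We distinguish two cases.
\begin{itemize}
\item If $\tau>\pi/2$, the term is $O(1)$.
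\item If $\tau\leqslant\pi/2$, then $F_{ab}>0$ and $F_{ab}\asymp\tau^{-2}$. The term is positive only if $\tau>\tau^*$, and then it is $O(1/\tau)=O(k/\nu)$.
\end{itemize}
So the sum of all positive terms is $O(k^2\log k)=O(n^{2/3}L)$.

Now consider the $p$ pairs of sites $(i,i+1)$ with $i\equiv i_0\pmod{k/p}$. For these $\tau=\sigma$ and $\tau^*-\tau\geqslant\pi/p$. Together they contribute at most $-c_0\sigma^{-2}=-c_0n^{2/3}L^{6/5}$, where $c_0>0$ is an absolute constant. By (\ref{eq:split}),
\[
N\,D\Phi(\theta)[Y]\leqslant n^{2/3}\big(-c_0L^{6/5}+O(L\log L)\big)<0 .
\]
This contradicts (\ref{eq:min}).
\qed

\subsection{From the reduced system to the full system}

\begin{theorem}\label{thm:exist}
For all admissible data with $n$ larger than an absolute constant, there is a CC of $n$ equal masses, with center of mass at the origin, which consists of
\begin{itemize}
\item $N$ bodies $q_j=\omega^j(1+O(\delta))$,
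\item $k$ sites of the form (\ref{eq:sat}), with $\mu_i$ bodies in the $i$-th site, $|y_a|\leqslant2h$ and all gaps larger than $\sigma$,
\item $\chi$ bodies at the origin.
\end{itemize}
The rotation by $2\pi/p$ maps this CC to itself and takes the $i$-th site to the $(i+k/p)$-th.
\end{theorem}
\textbf{Proof:}
Let $\theta$ minimize $\Phi$ on $\mathcal{D}$, and consider the configuration with coordinates $(\theta,u(\theta),\xi(\theta))$. The substitution
\[
\theta_i\mapsto\theta_{i+k/p}-2\pi/p,\qquad u_j\mapsto u_{j+N/p},\qquad\xi_i\mapsto\xi_{i+k/p}
\]
rotates a configuration by $-2\pi/p$ and relabels its bodies. It preserves $V$, $\Omega$, $X$ and the norms. By the uniqueness in Theorem~\ref{thm:red}, it preserves $\Phi$. It fixes every point of $\mathcal{D}$, and hence also our $u(\theta)$ and $\xi(\theta)$. This proves the asserted symmetry, and it shows that the sequence $\partial\Phi/\partial\theta_i$ has period $k/p$. By Lemma~\ref{lem:interior} this sequence is orthogonal to all sequences of period $k/p$. So it is zero.

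Together with (\ref{eq:fast}), this shows that $DV$ vanishes on every variation of the satellites and on every variation of the ring that lies in $X$. It also vanishes on the infinitesimal rotation of the whole configuration. The $u$-component of this rotation is $(\I(1+u_j))_j$. It does not belong to $X$, because $\sum_j(1+\re u_j)\neq0$. Since $X$ has codimension one, the gradient of $V$ with respect to every ring body and every satellite is zero.

If $\chi=1$, then $p\geqslant2$. The gradient with respect to the body at the origin is a vector invariant under the rotation by $2\pi/p$, so it is zero too. Thus we have a critical point of (\ref{eq:V}).
\qed

\section{Symmetries and the number of configurations}
\label{sec:count}

We first show that the sequence $\mu$ can be read off from the shape of the CC.

\begin{lemma}\label{lem:read}
Let $\mathcal{Q}$ and $\mathcal{Q}'$ be CCs given by Theorem~\ref{thm:exist} for the same $n,p,k,\chi$ and for sequences $\mu$ and $\mu'$. Let $\Lambda$ be a similarity with $\Lambda\mathcal{Q}=\mathcal{Q}'$. Put $\eta=1$ if $\Lambda$ preserves orientation and $\eta=-1$ otherwise. Then $\Lambda(0)=0$, and there is $r\in\mathbb{Z}$ such that, for all $i$, $\Lambda$ maps the $i$-th site of $\mathcal{Q}$ onto the $(r+\eta i)$-th site of $\mathcal{Q}'$. In particular $\mu_i=\mu'_{r+\eta i}$.
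\end{lemma}
\textbf{Proof:}
Both centers of mass are at the origin, so $\Lambda(0)=0$. Disregard the body at the origin, if there is one. The ring bodies have modulus $1+O(\delta)$ and the satellites have modulus $1+d+O(h)$. By (\ref{eq:order}), the satellites are exactly the bodies whose modulus exceeds the average of the largest and the smallest modulus. Two satellites belong to the same site exactly when the angle between them, seen from the origin, is less than $\sigma/2$.

Both descriptions are invariant under $\Lambda$. So $\Lambda$ maps sites onto sites. It preserves the cyclic order of their centers if $\eta=1$ and reverses it if $\eta=-1$.
\qed

\noindent\textbf{Proof of Theorems~\ref{thm:main} and~\ref{thm:cyclic}:}
Every symmetry fixes the center of mass. Under the rotation group of order $p$, each other point has an orbit of $p$ points. So the congruence in Theorem~\ref{thm:cyclic} is necessary.

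Now let $p\geqslant1$ and $n\geqslant n_0p^3$, with $n\equiv0$ or $1\pmod p$, and choose $\chi$ as in Definition~\ref{def:data}. Put
\[
x=n^{1/3}/p\geqslant n_0^{1/3},\qquad\ell=\lfloor2x\rfloor,\qquad k=p\ell .
\]
If $n_0$ is large, Theorem~\ref{thm:exist} provides a CC $\mathcal{Q}_\mu$ for each of the $2^\ell$ sequences $\mu:\mathbb{Z}/\ell\mathbb{Z}\to\{1,2\}$.

The dihedral group of the $2\ell$ maps $i\mapsto r+\eta i$ of $\mathbb{Z}/\ell\mathbb{Z}$ acts on these sequences. Each of its elements other than the identity has at most $\ell/2+1$ cycles, so it fixes at most $2^{\ell/2+1}$ sequences. Hence the number of orbits with trivial stabilizer is at least
\[
\frac{2^\ell-2\ell\cdot2^{\ell/2+1}}{2\ell}\geqslant\frac{2^\ell}{4\ell}\geqslant\frac{4^x}{16x}\geqslant e^x,
\]
provided that $n_0$ is large. Choose one sequence $\mu$ from each of these orbits. By Lemma~\ref{lem:read}, the corresponding CCs are pairwise non-equivalent.

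Let $\Lambda$ be a symmetry of one of these $\mathcal{Q}_\mu$. Since the stabilizer of $\mu$ is trivial, Lemma~\ref{lem:read} gives $\eta=1$ and $r\equiv0\pmod\ell$. So $\Lambda$ is a rotation about the origin that takes the center of the first site to the center of the $(1+r)$-th site. Its angle is therefore a multiple of $2\pi/p$. Conversely, all these rotations are symmetries by Theorem~\ref{thm:exist}. Thus the symmetry group of $\mathcal{Q}_\mu$ is exactly the rotation group of order $p$.

The case $p=1$ is Theorem~\ref{thm:main}, and the case $p\geqslant2$ is Theorem~\ref{thm:cyclic}.
\qed

\end{document}
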